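# Composition Operators in $L^2$-Spaces without Invariant Subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A piecewise affine bijection $\phi$ of the half-line, with slopes arbitrarily close to $1$, is constructed such that the bounded invertible operator $f\mapsto f\circ\phi$ on $L^2[0,\infty)$ has no nontrivial closed invariant subspace.

## 1. Preliminaries

### 1.1. Introduction

By Koopman's classical observation, an invertible measure-preserving transformation $\phi$ induces a unitary operator $C_\phi f=f\circ\phi$ on $L^2(\mu)$. The spectral theorem then supplies many invariant subspaces. When $\phi$ is only nonsingular, the composition operators $C_\phi$ and the weighted composition operators $C_{\phi,w}f=w\cdot(f\circ\phi)$ form a much wider class (see [15, 17]). The monograph of Budzyński, Jabłoński, Jung and Stochel [3] studies how much of normality survives in this class. In particular, it characterizes the bounded subnormal members, which have invariant subspaces by Brown's theorem [2]. Here we ask whether being a composition operator is by itself enough to guarantee an invariant subspace.

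This question goes back to the 1950s, when Bishop proposed the operators $f(x)\mapsto xf(\{x+\alpha\})$ as possible counterexamples to the invariant subspace problem. Affirmative results were obtained by Davie [6], MacDonald [11] and others (see [4]). Recently Gallardo-Gutiérrez and Monsalve-López [8] proved that $C_{\phi,w}$ has a nontrivial hyperinvariant subspace whenever $\phi$ is an ergodic measure-preserving transformation of a nonatomic probability space, $w$ is bounded and $\log|w|$ is integrable (see also [19]). Lattice homomorphisms of $\ell^2$ also have invariant subspaces [7], although those of $L^2$ need not have invariant sublattices [10].

In the opposite direction, the hyperinvariant subspace problem was solved negatively in [16] (see [13]). That operator is a direct integral of weighted shifts, so it has many invariant subspaces. The first Hilbert space operator without invariant subspaces was constructed in [5] (see [1, 18]), and Tradacete found a positive quasinilpotent one (see [18, Section 1.1]). As far as we know, none of the published counterexamples is a composition operator. We prove that such an example exists, and that it can be invertible and almost unitary.

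**Theorem 1.** *For every $\varepsilon\in(0,1)$ there is a bijection $\phi$ of $[0,\infty)$ such that*

(i) *$\phi$ is affine, with slope in $(1-\varepsilon,1+\varepsilon)$, on each interval of a locally finite partition of $[0,\infty)$,*

(ii) *the bounded invertible operator $C_\phi$ on $L^2[0,\infty)$ has no closed invariant subspace other than $\{0\}$ and $L^2[0,\infty)$.*

The measure has to be infinite, because otherwise the constants form an invariant subspace.

The last step of our proof, in which vectors are tested independently on many copies of a finite-dimensional space, is taken from [5] in the form given in [1, Lemma 2.3]. In those papers the tests come from perturbations of nilpotent matrices. We can only cut and stack intervals, so we need another source of tests. We take them from the commutant of a direct sum of bilateral weighted shifts. The main new result is Theorem 9. It says that, after further cutting and stacking, any finite commuting family of real normal matrix multipliers is imitated by scalar multipliers, with a norm bound that does not depend on the complexity of the family. We also use Riesz products as in the spectral theory of cutting and stacking (see [14]), and analytic functions with respect to an ordered group (see [9]).

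### 1.2. Notations and prerequisites

Hilbert spaces are complex. Bounded functions are identified with multiplication operators, and $\chi_E$ is the characteristic function of $E$. All groups are free abelian of finite rank. Their duals are tori with normalized Haar measure, and $\theta^g$ is the value of a character $\theta$ at $g$.

We use the central limit theorem, Hoeffding's inequality, Fuglede's theorem and three elementary estimates. If $X\geqslant0$ and $\|S\|\leqslant1$, then
$$\|[X^{1/2},S]\|^2\leqslant4\|[X,S]\|.\tag{1}$$
Indeed, $Y=(X+t^2)^{1/2}$ satisfies $Y[Y,S]+[Y,S]Y=[X,S]$, so $\|[X^{1/2},S]\|\leqslant2t+\|[X,S]\|/2t$ for all $t>0$. If $g\in C_c^\infty(\mathbb R)$ and $X,Y$ are selfadjoint, Fourier inversion gives
$$\|g(X)-g(Y)\|\leqslant C_g\|X-Y\|.\tag{2}$$
Finally, real unit vectors satisfy
$$\|a^{\otimes k}-b^{\otimes k}\|^2\leqslant k\|a-b\|^2.\tag{3}$$

**Caution.** Several proofs involve a small parameter $\eta$. In them, $A\approx B$ means that $\|A-B\|$ has a bound which tends to $0$ with $\eta$ and otherwise depends only on data fixed before $\eta$.

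## 2. Preparatory Concepts

This chapter describes cutting and stacking in terms of Fourier multipliers. New copies of an orbit are placed along new coordinates of a group $\mathbb Z\oplus\mathbb Z^s$. Lemma 2 brings us back to $\mathbb Z$.

### 2.1. Models and multipliers

A *model* $(G,I,\nu)$ consists of a group $G$, a finite set $I$ and positive rationals $\nu_i$, $i\in I$. We regard it as the measure space $G\times I$ in which each point of the *line* $G\times\{i\}$ has mass $\nu_i$. Let $\mathfrak h=L^2(I,\nu)$, with its standard orthonormal basis $\{\mathbf e_i\}$. The Fourier transform $f\mapsto\sum_gf(g,\cdot)\theta^g$ identifies $L^2(G\times I)$ with $L^2(\widehat G;\mathfrak h)$.

A *multiplier* is multiplication by a continuous matrix function $F$ on $\widehat G$. It may act between two models over the same group. It is *real* if it preserves real functions on $G\times I$, that is, if $F(\bar\theta)=\overline{F(\theta)}$ entrywise. It is *scalar* if its values are multiples of the identity, and *polynomial* if $\widehat F$ has finite support. A multiplier over $G$ is also a multiplier over $G\oplus\Gamma$. A finite family of commuting normal real multipliers is called *admissible*.

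A *finite matrix* is an operator $C=\chi_XC\chi_X$ with $X$ finite. A *weight* is a function $D\colon G\times I\to(0,\infty)$ which equals $1$ off a finite set. We write
$$\|A\|_D=\|DAD^{-1}\|$$
for the norm of $A$ on $L^2(D^2\nu)$. Translating finitely supported vectors to infinity shows that
$$\|F\|\leqslant\|F-C\|_D\tag{4}$$
for every multiplier $F$ and finite matrix $C$, provided $G\neq\{0\}$.

Suppose $G=\mathbb Z\oplus\mathbb Z^s$. For $t\in\mathbb N$ put
$$\kappa_t(k,g)=k+\sum_{j=1}^st^jg_j,\qquad F_t(z)=F(z,z^t,\dots,z^{t^s}).$$
The map $F\mapsto F_t$ is contractive and preserves products, adjoints and reality. For large $t$, the map $\kappa_t$ is injective on any given finite set. So it transports a finite matrix $C$ and a weight $D$ to $C_t$ and $D_t$ on $(\mathbb Z,I,\nu)$.

**Lemma 2.** *As $t\to\infty$, we have $\widehat{F_t}(\kappa_tg)\to\widehat F(g)$ for all $g\in G$, and*
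$$\limsup\|F_t-C_t\|_{D_t}\leqslant\|F-C\|_D.$$

*Proof.* By approximation we may assume that $F$ is polynomial, and then the first assertion is clear. Since $D(F-C)D^{-1}-F$ is a finite matrix, we may also assume that $D=1$.

Put $A=F-C$ and fix a box $\Lambda\subset G$. For large $t$, the compression of $A_t$ to any set $(x+\kappa_t\Lambda)\times I$ is a copy of the compression of $A$ to a translate of $\Lambda\times I$. Sum these compressions over $x\in\mathbb Z$ and divide by $|\Lambda|$. The result has norm at most $\|A\|$. It arises from $A_t$ by multiplying the entries with displacement $\kappa_tg$ by $|\Lambda\cap(\Lambda+g)|/|\Lambda|$. Only finitely many $g$ occur, so it is close to $A_t$, uniformly in $t$, when $\Lambda$ is large. ∎

### 2.2. Refinements

A *refinement* of $(G,I,\nu)$ consists of a model $(G\oplus\Gamma,I',\nu')$, a union $E$ of finitely many of its $G$-orbits, and a $G$-equivariant measure-preserving map $\pi\colon E\to G\times I$. The orbits in $E$ are called *copies* of the old lines. For a function $u$ on $G\times I$, let $\tilde u$ equal $u\circ\pi$ on $E$ and $0$ elsewhere. Then $Jf=\tilde f$ is an isometry, and $Ju=\tilde uJ$ for bounded $u$.

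A scalar multiplier $p$ over $G$ acts on each $G$-orbit separately. Hence
$$pJ=Jp,\qquad[p,\chi_E]=0,\qquad\|\tilde up\tilde v\|=\|upv\|.\tag{5}$$

A *lift* is a real multiplier $Q$ from $(G\oplus\Gamma,I,\nu)$ to $(G\oplus\Gamma,I',\nu')$ with $Q^*Q=1$. The map $S\mapsto S^Q:=QSQ^*$ takes admissible families to admissible families. A refinement with a lift *$\varepsilon$-preserves* $S$ if
$$\|S^Q\chi_E-JSJ^*\|\leqslant\varepsilon\quad\text{and}\quad\|\chi_ES^Q-JSJ^*\|\leqslant\varepsilon.$$
Refinements compose, with $J=J_2J_1$ and $Q=Q_2Q_1$.

**Lemma 3.** *If the first refinement $\varepsilon_1$-preserves $S$ and the second $\varepsilon_2$-preserves $S^{Q_1}$, then their composition $(\varepsilon_1+\varepsilon_2)$-preserves $S$.*

*Proof.* Here $E=\pi_2^{-1}(E_1)$. Thus $S^Q\chi_E$ is within $\varepsilon_2$ of $J_2S^{Q_1}J_2^*\chi_E=J_2S^{Q_1}\chi_{E_1}J_2^*$, which is within $\varepsilon_1$ of $JSJ^*$. The other inequality is symmetric. ∎

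### 2.3. Refinements of one line

A refinement of a single line of mass $1$ is specified by a finite list of copies $c$. The copy $c$ lies in a line $\iota(c)$ and has origin $(-h_c,x_c)\in G\oplus\Gamma$. Copies in the same line have distinct $x_c$, and $\sum_c\nu'_{\iota(c)}=1$.

For fixed $\theta\in\widehat G$, and in orthonormal coordinates, a function on $E$ is a vector $\zeta=(\zeta_c)$ with Fourier transform
$$\hat\zeta_\iota(\omega)=\sum_{\iota(c)=\iota}\zeta_c\,\theta^{-h_c}\omega^{x_c},\qquad\omega\in\widehat\Gamma.$$
The isometry $J$ corresponds to the unit vector $\xi_c=(\nu'_{\iota(c)})^{1/2}$. We call $\sigma(\theta,\omega)=\sum_\iota|\hat\xi_\iota(\omega)|^2$ the *density*. If $\sigma>0$, then $q=\hat\xi/\sqrt\sigma$ is a lift and $J=q\sqrt\sigma$. The *defect* is
$$d=\|q^*(\chi_E-JJ^*)\|=\|q^*\chi_E-\sqrt\sigma J^*\|=\|qq^*\chi_E-JJ^*\|.$$

The *$k$th power* of the refinement is obtained by applying it $k$ times in succession to all lines. Its group is $G\oplus\Gamma^k$, and its copies are $k$-tuples of copies. We denote their union by $E_k$.

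**Lemma 4.** *Suppose $\sigma\geqslant\frac12$.*

(i) *Assume that each line contains at most $m$ copies. Assume also that for every $x\ne0$ the sum of $\nu'_{\iota(c)}$ over the pairs $(c,c')$ with $\iota(c)=\iota(c')$ and $x_c-x_{c'}=x$ is at most $r$. Then $d^2\leqslant2mr$.*

(ii) *The $k$th power has density $\prod_j\sigma(\theta,\omega^{(j)})$ and defect at most $d$.*

(iii) *If $b\in C(\widehat\Gamma)$ and $b_j=b(\omega^{(j)})$, then $\|(1-\chi_{E_k})\sum_jb_j\chi_{E_k}\|\leqslant\sqrt k\,\|b\chi_E\|$.*

*Proof.* (i) If $\zeta\perp\xi$, then $\langle\hat\zeta(\omega),\hat\xi(\omega)\rangle$ has constant term $0$. Applying the Cauchy–Schwarz inequality to each of its other coefficients shows that its squared $L^2$-norm is at most $mr\|\zeta\|^2$. Now divide by $\sqrt\sigma$.

(ii) For fixed $\theta$, the contraction $\zeta\mapsto q^*\hat\zeta$ sends $\xi$ to the unit vector $\sqrt\sigma$. It is therefore the orthogonal sum of a rank-one isometry and a map of norm at most $d$. Its tensor powers have the same form.

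(iii) The $j$th summand takes values in functions supported where the $j$th coordinate is not occupied by a copy and all the other coordinates are. So the summands have orthogonal ranges. ∎

Call a nonzero element of $\mathbb Z^s$ *positive* if its last nonzero coordinate is positive.

**Lemma 5.** *For every $\varepsilon>0$ there are a refinement of one line, with all $h_c=0$ and defect at most $\varepsilon$, and a real scalar polynomial multiplier $b$ on $\widehat\Gamma$ having only positive frequencies, such that*
$$\|b\|\leqslant3,\qquad\|b\|_{L^2}\leqslant\varepsilon,\qquad\|bJ-J\|\leqslant\varepsilon,\qquad\|[b,\chi_E]\|\leqslant\varepsilon.$$

*Proof.* Fix a small rational $t>0$. Take a line of mass $1-2t$ with one copy at $x=0$, and a line of mass $t$ with copies at $x=0,1$. Then $\sigma=1+2t\operatorname{Re}\omega$. By Lemma 4, every power has defect at most $2\sqrt t$.

In the $k$th power put
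$$H=k^{-3/2}\Big(k+2\sum_{i<j}\bar\omega_i\omega_j\Big),\qquad b_0=\frac1{1+k^{-1/2}}-\frac1{1+H}.$$
Since $\operatorname{Re}H=k^{-3/2}|\sum_j\omega_j|^2\geqslant0$, the function $(1+H)^{-1}$ is bounded by $1$ and is a uniform limit of real polynomials in $H$. Its mean is $(1+k^{-1/2})^{-1}$. Thus $b_0$ has only positive frequencies, $|b_0|\leqslant2$, and $\|b_0\|_{L^2}\to0$ as $k\to\infty$.

Under the product density, $k^{-1}\sum_j\omega_j\to t$ in probability, so $b_0\to1$ in probability. Hence $\|b_0J-J\|\to0$. Fix a large $k$ and replace $b_0$ by a polynomial close to it. Then pass to the $l$th power of this refinement and average $b_0$ over the $l$ factors. Lemma 4(iii), applied to $b_0$ and $\bar b_0$, gives the last estimate for large $l$. ∎

## 3. Passing to Scalar Multipliers

The aim of this chapter is Theorem 9. Section 3.1 provides a pseudorandom sequence of signs. In Section 3.2 it is used to make one scalar multiplier imitate several given ones on different lines. Section 3.3 treats matrix multipliers.

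### 3.1. Sign patterns

Fix $n$ and finitely many $n\times n$ matrices $s$ with entries $\pm1$. For $L\in\mathbb N$ put $\tau_d=(L-|d|)_+/L^2$. Let $e_d=\pm1$ for $|d|<L$ and $e_d=0$ otherwise.

Let $\Omega_s$ be the set of $g\in\{1,\dots,L\}^{2n}$ such that $g_1,\dots,g_n$ are distinct, $g_{n+1},\dots,g_{2n}$ are distinct, and
$$e_{g_a-g_{n+b}}=s_{ab},\qquad1\leqslant a,b\leqslant n.$$
Write $\rho_{cc'}$ for the law of $g_c-g_{c'}$ when $g$ is uniform on $\Omega_s$.

**Lemma 6.** *For large $L$ the signs can be chosen so that all the sets $\Omega_s$ are nonempty and, as $L\to\infty$,*

(i) *$\sum_d|\rho_{a,n+b}(d)-\tau_d(1+s_{ab}e_d)|^2=o(1/L)$,*

(ii) *$\sum_d|\rho_{cc'}(d)-\tau_d|^2=o(1/L)$ if $c\neq c'$ lie in the same half of $\{1,\dots,2n\}$,*

(iii) *$|\sum_de_de_{d+m}|\leqslant L^{2/3}$ and $|\sum_d\tau_d\tau_{d+m}e_de_{d+m}|\leqslant L^{-4/3}$ for all $m\ne0$.*

*Proof.* Choose the signs independently and uniformly. For fixed $m\neq0$, the products $e_de_{d+m}$ are independent. So (iii) holds with probability tending to $1$ by Hoeffding's inequality.

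Fix $(c,c')$ as in (i) or (ii), and put
$$N(d)=2^{n^2}L^{-2n}\,\big|\{g\in\Omega_s:g_c-g_{c'}=d\}\big|.$$
Since $N(0)=O(1/L)$, we may ignore $d=0$. For $d\ne0$, dropping the distinctness conditions changes $N(d)$ by $O(L^{-2})$. Expanding $\prod_{a,b}(1+s_{ab}e_{g_a-g_{n+b}})$ then expresses $N(d)$ as a signed sum of the quantities
$$Z_F(d)=L^{-2n}\sum_{g_c-g_{c'}=d}\ \prod_{(a,b)\in F}e_{g_a-g_{n+b}},\qquad F\subseteq\{1,\dots,n\}^2.$$
The empty set, and in case (i) the set $\{(a,b)\}$, give the asserted main terms.

Every other $F$ contains a pair whose difference is nonconstant on the hyperplane $g_c-g_{c'}=d$. Two tuples contribute to $\mathbb EZ_F(d)^2$ only if this difference, in the first tuple, equals another of the differences involved. This is a nontrivial affine condition. For a difference from the second tuple this is clear, and for one from the first it holds because the hyperplane misses the origin. Hence $\mathbb EZ_F(d)^2=O(L^{-3})$.

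It follows that (i) and (ii) hold in probability with $N$ in place of $\rho$. Also $\sum_d\tau_de_d\to0$ in probability, so $\sum_dN(d)\to1$ by the Cauchy–Schwarz inequality. Normalizing $N$ completes the proof. ∎

### 3.2. The scalar case

In the next lemma it is essential that $p$ and $\Phi$ do not depend on $m$. We write $\Phi(t)=\Phi(t,\cdot)$. The isometry $L^2(\widehat G)\to L^2(\widehat G\times\widehat\Gamma)$ of multiplication by $\Phi(f(\theta),\omega)$ is denoted by $\Phi(f)$.

**Lemma 7.** *Let $f_1,\dots,f_M$ be real scalar multipliers over $G$ and let $\varepsilon>0$. There exist a group $\Gamma$, a real scalar multiplier $p$ on $\widehat\Gamma$, a continuous function $\Phi\colon\mathbb C\times\widehat\Gamma\to\mathbb R$ with $\Phi(\bar t,\bar\omega)=\Phi(t,\omega)$, and $M$ refinements of one line over $G\oplus\Gamma$, with data $E_m,J_m$ and lifts $q_m$, such that*

(i) *$\|\Phi(t)\|_2=1$ and $\|\Phi(t)-\Phi(t')\|_2\leqslant|t-t'|$ for all $t,t'$, and $\|\Phi(t)\|_4^4\leqslant\exp|t|^2$ for $|t|\leqslant\max_m\|f_m\|$,*

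(ii) *$\|q_m^*\chi_{E_m}-\Phi(f_m)J_m^*\|\leqslant\varepsilon$ and $\|J_m-q_m\Phi(f_m)\|\leqslant\varepsilon$,*

(iii) *$\|J_m^*pJ_m-f_m\|\leqslant\varepsilon$,*

(iv) *$\|\tilde up\tilde v\|\leqslant4\|uf_mv\|+\varepsilon$ in the $m$th refinement whenever $|u|,|v|\leqslant1$,*

(v) *$\|(1-\chi_{E_m})p\chi_{E_m}\|\leqslant7$.*

*Proof.* We write $f$ for $f_m$. All numerical parameters are chosen simultaneously for all $m$.

*Step 1: a sign matrix.* Choose a box $\Lambda\subset G$ for which the Fejér mean $|\Lambda|^{-1}\sum_{h,h'\in\Lambda}\hat f(h-h')\theta^{h-h'}$ is within $\eta$ of $f$. Fix a positive integer $\ell\geqslant\max_m\|f_m\|$. Let $\beta$ be a large integer, put $n=\beta\ell|\Lambda|$, and let $h_1,\dots,h_n$ list each element of $\Lambda$ equally often. Set
$$F_{ab}=\frac{|\Lambda|}{n}\,\hat f(h_a-h_b).$$

Choose independent signs $s_{ab}$ with means $\beta F_{ab}\in[-1,1]$. The expected fourth power of the Schatten $4$-norm of $s-\beta F$ is $O(n^3)$. So we can fix $\beta$ and $s$ such that
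$$\|s/\beta-F\|\leqslant\eta,\qquad n/\beta^2\leqslant\eta.$$
Then $f'=(\beta n)^{-1}\sum_{a,b}s_{ab}\theta^{h_a-h_b}$ is within $2\eta$ of $f$.

The matrix multiplier $s(\theta)=(s_{ab}\theta^{h_a-h_b})$ satisfies
$$\|u\,s(\cdot)\,v\|\leqslant\beta(\|ufv\|+\eta),\qquad|u|,|v|\leqslant1.\tag{6}$$
To see this, note that up to a zero summand $(F_{ab}\theta^{h_a-h_b})$ is the compression to $\ell^2(G\times\Lambda)$ of convolution by $\hat f$ along the diagonal of $G\times G$. The substitution $(g,h)\mapsto(g,h-g)$ turns this convolution into $f\otimes1$ and leaves $u\otimes1$ and $v\otimes1$ unchanged. (This is Fell's absorption argument.)

*Step 2: one refinement.* Let $L=k\beta^2$ with $k$ large, and apply Lemma 6. Use the additional group $\mathbb Z^2$. Take one line of mass $\frac12$ with a single copy. For each $g\in\Omega_s$ take a line of mass $1/(4n|\Omega_s|)$ with $2n$ copies, whose origins are $(-h_a,(g_a,1))$ and $(-h_b,(g_{n+b},0))$. Then $\sigma\geqslant\frac12$. By Lemma 4(i), the squared defect is at most $4n^2\max\rho_{cc'}(d)$, which tends to $0$ as $L\to\infty$.

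Put
$$\Theta(\omega)=\omega_2\sum_de_d\omega_1^d,\qquad\psi(\omega)=\frac\beta4\,\bar\omega_2\sum_d\tau_de_d\bar\omega_1^d.$$
On each line with $2n$ copies, the compression of $\Theta$ to the copies is $\begin{pmatrix}0&s(\theta)\\0&0\end{pmatrix}$. On the remaining line it is $0$. Together with Lemma 6(iii), this gives, for large $L$,
$$J^*\Theta J=\frac\beta4f',\qquad\|\Theta\chi_E\|^2\leqslant3L,\qquad k\|\psi\|_2^2\leqslant\frac1{16},\qquad\|\psi\|_\infty=o(1).\tag{7}$$

With $h_{n+b}=h_b$, the density equals
$$\sigma=1+\frac1{4n}\sum_{c\ne c'}\theta^{h_{c'}-h_c}\,\mathbb E_{g\in\Omega_s}\,\omega^{x_c-x_{c'}}.$$
By Lemma 6,
$$\sigma=1+2\operatorname{Re}(f'\psi)+K+R,$$
where $|K|\leqslant n\sum_d\tau_d\omega_1^d$ and $\|R(\theta,\cdot)\|_2^2=o(1/L)$ uniformly in $\theta$. The sum $\sum_d\tau_d\omega_1^d$ is nonnegative with mean $1/L$, so $k\|K(\theta,\cdot)\|_1\leqslant n/\beta^2\leqslant\eta$.

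Let $x=\operatorname{Re}(f\psi)$, so that $|x|\leqslant\frac14$ for large $L$. With $y=\sigma-1-2x$ we have
$$|\sqrt\sigma-\sqrt{1+2x}|^2\leqslant\min\{|y|,y^2\}\leqslant2|K|+4(y-K)^2,\qquad|\sqrt{1+2x}-1-x|\leqslant x^2.$$
Consequently, uniformly in $\theta$,
$$k\|\sqrt\sigma-(1+x)\|_2^2=O(\eta)+o(1).\tag{8}$$

*Step 3: the $k$th power.* Pass to the $k$th power and define
$$p=\frac4{\beta k}\sum_{j=1}^k\Theta(\omega^{(j)}),\qquad\Phi(t)=\bigg(\frac{1+\operatorname{Re}(t\psi)}{\|1+\operatorname{Re}(t\psi)\|_2}\bigg)^{\otimes k}.$$
The denominator is at least $1$ because $\psi$ has mean zero. So the Lipschitz bound in (i) follows from (3) and (7). The fourth moment bound follows from $\int(1+x)^4\leqslant1+11\int x^2$, which holds when $\int x=0$ and $|x|\leqslant1$.

Lemma 4(ii), (3) and (8) give (ii). The first formula in (7) gives (iii). The compression of $\Theta(\omega^{(j)})$ to the copies acts only in the $j$th tensor factor, so (6) gives (iv). Finally, Lemma 4(iii) bounds the norm in (v) by $\frac4{\beta k}\sqrt{3Lk}=4\sqrt3<7$. ∎

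### 3.3. The matrix case

Commutativity enters in the next proof through the unitary invariance of Gaussian vectors.

**Lemma 8.** *Let $\mathscr S$ be an admissible family of contractions on $(G,I,\nu)$, let $A\in\mathscr S$ and let $\varepsilon>0$. There are a refinement with a lift which $\varepsilon$-preserves every member of $\mathscr S$, and a real scalar multiplier $p$, such that*

(i) *$\|J^*pJ-A\|\leqslant\varepsilon$,*

(ii) *$\|\tilde up\tilde v\|\leqslant4\|uAv\|+\varepsilon$ whenever $|u|,|v|\leqslant1$,*

(iii) *$\|p\chi_E\|\leqslant8+7\sup_\theta\|A(\theta)\|_{\rm HS}$.*

*Proof.* We choose $\eta$, then $n$, then $M$.

*Step 1: a quadratic form.* Let $n$ be large and such that all $n_i=n\nu_i$ are integers. Let $B=\bigsqcup_iB_i$ with $|B_i|=n_i$. Define an isometry $W\colon\mathfrak h\to\mathbb C^B$ by $W\mathbf e_i=n_i^{-1/2}\chi_{B_i}$. Let $A^\circ$ be $WAW^*$ with its diagonal deleted, so that $\|A^\circ-WAW^*\|\leqslant\eta$ for large $n$. For $\omega\in\mathbb T^B$ put $\gamma(\omega)=W^*\bar\omega$ and
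$$f(\theta,\omega)=\langle A(\theta)\gamma,\gamma\rangle-\operatorname{tr}A(\theta)=\sum_{b\ne b'}A^\circ_{bb'}(\theta)\,\omega_b\bar\omega_{b'}.$$

Let $\Phi$ be any $1$-Lipschitz map of $\mathbb C$ into the unit sphere of a real $L^2$-space. Consider the matrix-valued $L^1$-function
$$\Xi_0(\theta)=\int\Phi(f(\theta,\omega))^2\,\gamma(\omega)\gamma(\omega)^*\,d\omega.$$
We claim that for large $n$, uniformly in $\theta$ and $\Phi$,
$$\|[\Xi_0(\theta),S(\theta)]\|_{L^1}\leqslant\eta,\qquad S\in\mathscr S.\tag{9}$$

As $n\to\infty$, the vector $\gamma$ converges in law, with all moments bounded, to a standard complex Gaussian vector in $\mathfrak h$. As an $L^1$-valued function of $\gamma$, the integrand has norm $|\gamma|^2$ and local Lipschitz constant $O(1+|\gamma|^3)$, uniformly in $\theta$ and $\Phi$. So it suffices to show that the commutator vanishes for Gaussian $\gamma$.

By Fuglede's theorem, the real and imaginary parts of $S(\theta)$ commute with $A(\theta)$. The unitary groups they generate preserve both the Gaussian law and $\langle A(\theta)\gamma,\gamma\rangle$. Hence they commute with the Gaussian integral. This proves (9), and we fix $n$.

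*Step 2: the refinement.* Over $G_1=G\oplus(\mathbb Z^B)^M$ take $M$ lines of mass $1/(nM)$. For each $b\in B_i$, place in the $m$th line a copy of the old line $i$, at the $b$th basis vector of the $m$th summand $\mathbb Z^B$. This is a refinement; denote its data by $E_0,J_0$.

For fixed $\theta$, a function on $E_0$ is a vector $\zeta=(\zeta_m)\in(\mathbb C^B)^M$. Its Fourier transform on the $m$th line is $\zeta_m\cdot\omega_m=\sum_b\zeta_{mb}\omega_{mb}$, and $J_0a=(M^{-1/2}Wa)_m$.

Put $f_m=f(\theta,\omega_m)$ and $\gamma_m=\gamma(\omega_m)$. The compression of $f_m$ to the copies in the $m$th line is $A^\circ$. Each remaining monomial in the expansion of $f_m\,(\zeta_m\cdot\omega_m)$ occurs at most twice, so
$$\|f_m\,(\zeta_m\cdot\omega_m)\|_2\leqslant\sqrt3\,\|A(\theta)\|_{\rm HS}\,|\zeta_m|.$$

Apply Lemma 7 over $G_1$ to $f_1,\dots,f_M$ with accuracy $\eta$, and refine the $m$th line by the $m$th refinement. Adjoin also the model $(G_1\oplus\Gamma,I,\nu)$, with no copies in it. Assertions (i)–(iii) follow from the preceding paragraph and Lemma 7(iii)–(v).

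*Step 3: the lift.* Let $q=\bigoplus_mq_m$ and define
$$Va=\big(M^{-1/2}\Phi(f_m)\langle a,\gamma_m\rangle\big)_m,\qquad\Xi=V^*V=\frac1M\sum_m\Phi(f_m)^2\gamma_m\gamma_m^*,$$
$$R=(\Xi+\eta^2)^{1/2},\qquad Qa=(qVR^{-1}a,\ \eta R^{-1}a).$$
The second component of $Q$ lies in the adjoined model. Then $Q$ is a lift.

Fix $\theta$. All estimates below are uniform in $\theta$, and norms are $L^2$-norms in the remaining variables. When the variable in $\widehat\Gamma$ is fixed, the summands of $\Xi$ are independent with mean $\Xi_0$. By Lemma 7(i), their second moments are bounded independently of $M$. Thus $\|\Xi-\Xi_0\|_2=O(M^{-1/2})$. For large $M$, (1) and (9) give
$$SRa\approx RSa,\qquad S\in\mathscr S,\ a\in\mathfrak h,\ |a|\leqslant1.\tag{10}$$

Let $y$ be a unit vector supported on $E$, and put $\zeta=(J_m^*y)_m\in(\mathbb C^B)^M$. Since $VR^{-1}$ is a contraction, Lemma 7(ii) yields
$$Q^*y\approx R^{-1}Y\zeta,\qquad Y\zeta:=M^{-1/2}\sum_m\Phi(f_m)^2(\zeta_m\cdot\omega_m)\,\gamma_m.$$

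If $y=Ja$, then $Y\zeta=\Xi a$, so $Q^*Ja\approx Ra$. By (10) and Lemma 7(ii),
$$S^QJa\approx QRSa=(qVSa,\ \eta Sa)\approx JSa.$$

If $y\perp\operatorname{ran}J$, then $\sum_m\sum_{b\in B_i}\zeta_{mb}=0$ for each $i$. By symmetry, $\int\Phi(f)^2\omega_b\gamma\,d\omega$ is the same for all $b\in B_i$. So the means of the independent summands of $Y\zeta$ add up to zero. Summing their variances gives $\|Y\zeta\|=O(M^{-1/2})$. As $\|R^{-1}\|\leqslant1/\eta$, we get $S^Qy\approx0$ for large $M$.

Hence $S^Q\chi_E\approx JSJ^*$. The same argument applies to $S^*$. ∎

Repeating this step and averaging makes $p$ almost commute with $\chi_E$. That will allow us to estimate its weighted norms.

**Theorem 9.** *Let $\mathscr S$ be an admissible family of contractions on $(G,I,\nu)$ and let $\varepsilon>0$. There are a refinement with a lift $Q$, and real scalar multipliers $p_S,r_S$ for $S\in\mathscr S$, such that*

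(i) *$\|QQ^*\chi_E-JJ^*\|\leqslant\varepsilon$,*

(ii) *$p_S$ is polynomial, $\|p_S\|\leqslant10$, $\|J^*p_SJ-S\|\leqslant\varepsilon$ and $\|[p_S,\chi_E]\|\leqslant\varepsilon$,*

(iii) *$\|\tilde up_S\tilde v\|\leqslant4\|uSv\|+\varepsilon$ whenever $|u|,|v|\leqslant1$,*

(iv) *$\|r_S\|\leqslant\|S\|$, $\|r_SJ-JS\|\leqslant\varepsilon$ and $\|r_S^*J-JS^*\|\leqslant\varepsilon$.*

*Proof.* We may assume that $1\in\mathscr S$. Choose a large $l$ and then a small $\eta$. Apply Lemma 8 successively $n=l|\mathscr S|$ times with accuracy $\eta$, each time to the current lift of $\mathscr S$. Let the lift of each $S$ play the role of $A$ exactly $l$ times. Lemma 3 gives (i).

Let $Z_j$ be the union, in the final model, of the copies of all lines of the $j$th model. Thus $E=Z_0\subseteq Z_1\subseteq\dots\subseteq Z_n$. Let $p_j$ be the multiplier produced at a step $j$ devoted to $S$. By (5) and Lemmas 3 and 8, we have $J^*p_jJ\approx S$, and $\|\tilde up_j\tilde v\|\leqslant4\|uSv\|+5n\eta$. Moreover,
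$$(1-\chi_E)p_j\chi_E=\chi_{Z_{j-1}\setminus E}\,p_j\chi_E+\chi_{Z_j\setminus Z_{j-1}}\,p_j\chi_E.$$

The first term is $\approx0$. This follows from Lemma 8(ii), because the current lift of $S$ almost commutes with the projection onto the copies of the original lines. The second term has norm at most $C_0=8+7|I|^{1/2}$, because lifts preserve Hilbert–Schmidt norms. For different $j$, the second terms have orthogonal ranges. The same statements hold for $p_j^*$, since $\|p_j^*\chi_E\|=\|p_j\chi_E\|$.

Hence the average $p$ of the $l$ multipliers devoted to $S$ satisfies
$$\|[p,\chi_E]\|\leqslant C_0l^{-1/2}+5n\eta.$$
All the errors obtained so far can therefore be made arbitrarily small.

Take an odd real $g\in C_c^\infty(\mathbb R)$ with $|g|\leqslant6$ and $g(t)=t$ on $[-5,5]$. Let $X$ be $\operatorname{Re}p$ or $\operatorname{Im}p$, and let $X_0$ be its block-diagonal part with respect to $\chi_E$. The $E$-block has norm at most $5$, so $g(X_0)\chi_E=X_0\chi_E$. By (2), $g(X)\chi_E$ is as close to $X\chi_E$ as we wish. So a sufficiently accurate Fejér mean $p_S$ of $g(\operatorname{Re}p)+ig(\operatorname{Im}p)$ satisfies (ii) and (iii).

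Since $P=QQ^*$ commutes with $p_S$, we have, with arbitrarily small errors,
$$p_SJ\approx Pp_SJ\approx P\chi_Ep_SJ\approx JJ^*p_SJ\approx JS,$$
and likewise $p_S^*J\approx JS^*$. Let $F$ be the radial retraction of $\mathbb C$ onto the disc of radius $\|S\|$. Approximating $F$ on $\{|z|\leqslant10\}$ by polynomials in $z$ and $\bar z$ shows that $r_S=F(p_S)$ satisfies (iv). ∎

## 4. The Transformation

Section 4.1 contains the inductive step. In Section 4.2 we pass to the limit and prove Theorem 1. Some consequences are collected in Section 4.3.

### 4.1. The inductive step

A *stage* consists of the following data.

> **(AS)** $(\mathbb Z,I,\nu)$ is a model, $D$ is a weight equal to $1$ off a *window* $X=\{-R,\dots,R\}\times I$, and $\mathscr C$ is a finite set of operators on $K=L^2(X,\mu)$, where $\mu=D^2\nu$. The set $\mathscr C$ contains $0$. There is an admissible family $\{S_C:C\in\mathscr C\}$ with $\|S_C-C\|_D<\frac1{10}$.

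The sets $\{-R,\dots,R\}\times\{i\}$ are called *columns*. A Laurent polynomial acts as a scalar multiplier, with $z$ the forward shift. Norms of vectors in $K$ and of operators on $K$ refer to $\mu$.

**Proposition 10.** *Suppose (AS) holds. Let $\mathscr P$ be a finite set of Laurent polynomials and let $\varepsilon>0$. Then there is a new stage, marked by primes, whose window may be enlarged at will and which has the following properties.*

(a) *There are a set $E=E_-\sqcup E_+\subset X'$ and a map $\pi\colon E\to X$. Each $E_\pm$ is a disjoint union of segments, each of which $\pi$ translates onto a column, and on each of which $\mu'$ is a constant multiple of $\mu\circ\pi$. The image under $\pi$ of $\mu'|_{E_\pm}$ is $\mu/2$. Thus $Jf=\chi_E\cdot(f\circ\pi)$ and $J_\pm=\sqrt2\,\chi_{E_\pm}J$ are isometries from $K$ to $K'$.*

(b) *$J_-C_-J_-^*+J_+C_+J_+^*\in\mathscr C'$ for all $C_-,C_+\in\mathscr C$.*

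(c) *If $x,y\in K'$ are within $\frac14$ of the set $\{Ja:\frac78\leqslant\|a\|\leqslant1\}$, then $|\langle Cx,y\rangle|\geqslant1$ for some $C$ with $\pm C\in\mathscr C'$.*

(d) *For each $C\in\mathscr C$ there is a Laurent polynomial $p$ with $\|p\|_{D'}<4\|C\|+11$ and $\|J^*pJ-C\|<\frac1{10}$ on $K$.*

(e) *There is a polynomial $b$ with $b(0)=0$, $\|b\|_{D'}<4$ and $\|J^*bJ-\frac12\|<\varepsilon$ on $K$.*

(f) *$\|p\|_{D'}<\|p\|_D+\varepsilon$ for all $p\in\mathscr P$.*

*Proof.* Let $\varkappa$ be the maximum of $D$ and $1/D$, and choose $\eta$ small.

*Step 1: refining.* By (4), each $S_C$ is a contraction. Apply Theorem 9 with accuracy $\eta$. Take two disjoint replicas of the resulting model, with masses halved. Refine every line of the first replica as in Lemma 5, with accuracy $\eta$. Refine every line of the second trivially, by one copy at the origin of the same additional group.

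We obtain a refinement of the original model over $\mathbb Z\oplus\mathbb Z^s$, with lines $I_-\sqcup I_+$. Define $J_\pm$ as in (a), for the moment on whole lines. In orthonormal coordinates, $Q_-=q\otimes Q$ and $Q_+=Q$ are real isometric multipliers into the two halves. Put
$$P=Q_-Q_-^*+Q_+Q_+^*,\qquad w=\min\{1,|b|\},$$
with $b$ from Lemma 5. Then
$$P\chi_E\approx J_-J_-^*+J_+J_+^*,\qquad wJ_-\approx J_-,\qquad wJ_+\approx0.$$
Let $D_0$ equal $D\circ\pi$ on $E$ and $1$ elsewhere. Conjugation by $D_0$ increases errors by a factor of at most $\varkappa^2$.

Given $C_\pm\in\mathscr C$, write $S_\pm=S_{C_\pm}$ and set
$$S'=\big(w\,r_{S_-}+(1-w)\,r_{S_+}\big)P,\qquad C'=J_-C_-J_-^*+J_+C_+J_+^*.$$
Up to a small error, $S'$ is the orthogonal sum of $J_-S_-J_-^*+J_+S_+J_+^*$ on $E$ and an operator of norm at most $\max\|S_\pm\|$ off $E$. Since $D_0=1$ off $E$, (4) shows that for small $\eta$
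$$\|S'-C'\|_{D_0}<\tfrac1{10},\qquad\|(1-P)J_\pm\chi_X\|<\frac1{8\varkappa^2}.\tag{11}$$

Likewise $p_{S_C}$ is almost block diagonal. By Theorem 9(iii), with $u=D/\varkappa$ and $v=1/(\varkappa D)$, its weighted norm is at most $\max\{4\|S_C\|_D,10\}$ plus a small error. By (5), the last refinement does not change this norm. So the inequalities in (d) hold with $D_0$ in place of $D'$.

The multiplier $b$ involves only the last variables, and on both halves it almost commutes with the projection onto the copies of the last refinement. Hence $\|b\|_{D_0}<4$. Also $bJ_-\approx J_-$ and $bJ_+\approx0$, so $J^*bJ\approx\frac12$. Finally, $\|p\|_{D_0}=\|p\|_D$ for $p\in\mathscr P$, by (4) and (5).

*Step 2: returning to $\mathbb Z$.* Restrict $\pi$ to $\pi^{-1}(X)$ and apply Lemma 2 with $t$ large. All the strict inequalities above persist, and $b$ becomes an ordinary polynomial vanishing at $0$.

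Replace the scalar factors of the multipliers $S'$ by nearby real Laurent polynomials. Replace $Q_\pm$ by $F_\pm(F_\pm^*F_\pm)^{-1/2}$, where $F_\pm$ is a real polynomial multiplier close to $Q_\pm$, and redefine $P$ accordingly. The inequalities still hold, and all these multipliers are now analytic near $\mathbb T$. We keep the notation, and denote the masses of this model by $\nu_0$.

*Step 3: changing the measure.* Choose $R_0$ so that $E$ lies in $\{|k|\leqslant R_0\}$. For $\alpha>0$ and $0<h\leqslant\infty$ put
$$\lambda_h(k)=\min\{\alpha(|k|-R_0)_+,\,h\}.$$
For finite $h$ with $e^{2h}$ rational, define
$$\nu'=e^{2h}\nu_0,\quad D'=D_0e^{\lambda_h-h}\quad\text{on }I_-,\qquad\nu'=e^{-2h}\nu_0,\quad D'=D_0e^{h-\lambda_h}\quad\text{on }I_+.$$
Then $D'$ is a weight. The measure $\mu'=D'^2\nu'$ agrees with $D_0^2\nu_0$ on $E$, which gives (a).

Let $U_h\colon L^2(\mu')\to L^2(\nu_0)$ be the unitary operator of multiplication by $D_0e^{\lambda_h}$ on $I_-$ and by $D_0e^{-\lambda_h}$ on $I_+$. Each multiplier $F$ occurring in the weighted estimates above is analytic and leaves both halves invariant, and
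$$\|e^{\pm\lambda_h}Fe^{\mp\lambda_h}-F\|\leqslant\sum_k\|\widehat F(k)\|\,(e^{\alpha|k|}-1).$$
Fix $\alpha$ so small that (d), (e), (f) and $\|S'-C'\|_{D'}<\frac1{10}$ hold for every $h$.

*Step 4: new members of $\mathscr C'$.* For $i,j\in I$ choose pairwise disjoint nonempty open sets $O_{ij}\subset\mathbb T$, each symmetric under conjugation. Put $B_{ij}=Q_+\mathbf e_i\mathbf e_j^*Q_-^*$. For a real scalar multiplier $\vartheta$ supported in $O_{ij}$, consider the compact operator
$$A=D_0e^{-\lambda_\infty}\,\vartheta B_{ij}\,e^{-\lambda_\infty}D_0^{-1}\quad\text{on }L^2(\nu_0).\tag{12}$$

Let $\mathscr K$ be the set of vectors of $L^2(\nu_0)$ within $\frac14$ of $\{Jg:g\in L^2(X,\nu),\ \frac78\leqslant\|g\|\leqslant1\}$. It is weakly compact, and it contains the images under $U_h$ of the vectors in (c). We claim that for all $x,y\in\mathscr K$ some operator (12) satisfies $\langle Ax,y\rangle\neq0$.

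Let $\|x-Jg\|\leqslant\frac14$ and put $x_1=e^{-\lambda_\infty}D_0^{-1}x$. Then
$$|\langle x_1,J_-Dg\rangle|=|\langle x,J_-g\rangle|\geqslant\frac{\|g\|^2}{\sqrt2}-\frac{\|g\|}4>\frac14.$$
If $Q_-^*x_1$ were zero, the left side would equal $|\langle x_1,(1-P)J_-Dg\rangle|$, which is less than $\frac14$ by (11). So $Q_-^*x_1\ne0$. In the same way $Q_+^*y_1\ne0$, where $y_1=e^{-\lambda_\infty}D_0y$.

The sequences $x_1$ and $y_1$ decay exponentially. Hence $Q_-^*x_1$ and $Q_+^*y_1$ are real-analytic functions on $\mathbb T$. Choose nonzero components $(Q_-^*x_1)_j$ and $(Q_+^*y_1)_i$. Each has only finitely many zeros, so
$$\int_{\mathbb T}\vartheta\,(Q_-^*x_1)_j\,\overline{(Q_+^*y_1)_i}\ne0$$
for some continuous $\vartheta$ supported in $O_{ij}$. Such functions are spanned by real multipliers supported in $O_{ij}$, and the claim follows.

Since $A$ is compact, $\langle Ax,y\rangle$ is weakly continuous on $\mathscr K\times\mathscr K$. By compactness and rescaling, there are finitely many operators (12) such that each pair in $\mathscr K\times\mathscr K$ satisfies $|\langle Ax,y\rangle|\geqslant2$ for one of them. For each of these choose a finite matrix $A_0$ with $\|A-A_0\|<\frac1{20}$. None of these choices depends on $h$.

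The adjoint of $B_{ij}$ with respect to $\nu'$ is $e^{-4h}B_{ij}^*$, where $B_{ij}^*$ is the adjoint with respect to $\nu_0$. Thus
$$S=\vartheta\,(B_{ij}+e^{-4h}B_{ij}^*)$$
is a real normal multiplier of the new model. After conjugation by $U_h$, its first summand tends to $A$ in norm as $h\to\infty$, and its second summand is $O(e^{-2h})$. Fix $h$ so large that $\|S-C\|_{D'}<\frac1{10}$ for each of the matrices $C=U_h^{-1}A_0U_h$.

Let $\mathscr C'$ consist of these matrices, their negatives and the matrices $C'$ of Step 1. The corresponding multipliers commute, because $PB_{ij}=B_{ij}P=B_{ij}$ and the sets $O_{ij}$ are disjoint. So (AS), (b) and (c) hold for every sufficiently large window. ∎

### 4.2. Proof of Theorem 1

Choose $\varepsilon_N>0$ whose sum $\delta$ satisfies $(1+\delta)^2<1+\varepsilon$. Start with one line of mass $1$, $D_0=1$, $X_0=\{0\}$, $\mathscr C_0=\{0\}$ and $\mathscr P_0=\{z,z^{-1}\}$. Obtain stage $N+1$ from stage $N$ by applying Proposition 10 with $\mathscr P_N$ and $\varepsilon_N$. Let $\mathscr P_{N+1}$ consist of $\mathscr P_N$ and the polynomials supplied by (d) and (e).

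Take $X_{N+1}$ so large that $\mu_{N+1}(X_{N+1})\geqslant N$ and that it contains all points within distance $d_N$ of $E_N$ along the lines. Here $d_N$ is the largest modulus of an exponent occurring in $\mathscr P_{N+1}$.

*Step 1: the map $\phi$.* We assign to each $x\in X_N$ a half-open interval $\Delta_N(x)$ of length $\mu_N(x)$, so that these intervals partition $[0,\mu_N(X_N))$. Suppose this has been done at stage $N$. By (a), the segments over a column carry fractions $t_1,\dots,t_m\leqslant\frac12$ of its mass, with $\sum_jt_j=1$. Cut every interval of the column in these proportions, in the same order, and assign the pieces to the points of the segments. Give the remaining points of $X_{N+1}$ new intervals further to the right.

Let $\phi$ map $\Delta_N(k,i)$ onto $\Delta_N(k-1,i)$ by an increasing affine map whenever both points are in $X_N$. These definitions are consistent. At stage $N+1$, both $\phi$ and $\phi^{-1}$ are defined on all the intervals of stage $N$. So $\phi$ is a bijection of $[0,\infty)$ with locally finitely many affine pieces. Its slopes are ratios of masses of neighbouring points. By (f), $\|z^{\pm1}\|_{D_N}\leqslant1+\delta$, so the slopes lie between $(1+\delta)^{-2}$ and $(1+\delta)^2$. This proves (i).

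Identify $K_N$ with the corresponding space of step functions. Then each $J$ becomes an inclusion. The orthogonal projections $P_N$ onto $K_N$ tend strongly to $1$, because each interval is at least halved at every step.

Put $T=C_\phi$. If $p\in\mathscr P_{N+1}$ and $f\in K_N$, then $p(T)f=pJf$ by the choice of the window. Together with (f), this gives
$$\|p(T)\|\leqslant\|p\|_{D_{N+1}}+1,\qquad p\in\mathscr P_{N+1}.\tag{13}$$

*Step 2: negative powers.* Let $b_N$ be the polynomials from (e). By (13), the operators $b_N(T)$ are uniformly bounded, and so they tend weakly to $\frac12$. Hence the operators $2T^{-1}b_N(T)$, which are polynomials in $T$, tend weakly to $T^{-1}$. Every closed $T$-invariant subspace is therefore $T^{-1}$-invariant. It remains to show that for any unit vectors $x,y$ there is a Laurent polynomial $p$ with $\langle p(T)x,y\rangle\ne0$.

*Step 3: testing on copies.* Here we follow [5] and [1, Lemma 2.3]. Fix $n$ such that $a=P_{n-1}x$ and $a'=P_{n-1}y$ are within $\frac18$ of $x$ and $y$. Put $M=\max\{\|C\|:C\in\mathscr C_n\}$.

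For $N\geqslant n$ and $s\in\{-,+\}^{N-n}$, let $J_s\colon K_n\to K_N$ be the corresponding product of the maps $J_\pm$. These isometries have orthogonal ranges, and $2^{-(N-n)/2}\sum_sJ_s$ is the inclusion. Put
$$x_s=2^{(N-n)/2}J_s^*P_Nx,\qquad y_s=2^{(N-n)/2}J_s^*P_Ny.$$
The average of $\|x_s-a\|^2$ over $s$ is at most $\|P_Nx-a\|^2\leqslant\frac1{64}$, and similarly for $y$. By Chebyshev's inequality, at least half of all $s$ satisfy $\|x_s-a\|\leqslant\frac14$ and $\|y_s-a'\|\leqslant\frac14$.

For each such $s$, (c) gives $C_s\in\mathscr C_n$ with $|\langle C_sx_s,y_s\rangle|\geqslant1$. Either the real part or the imaginary part of this number has modulus at least $\frac12$ for at least a quarter of all $s$. Adjust the signs of $C_s$ for those $s$, and put $C_s=0$ for all other $s$. By (b), the operator $C=\sum_sJ_sC_sJ_s^*$ belongs to $\mathscr C_N$. It satisfies
$$\|C\|\leqslant M,\qquad|\langle CP_Nx,P_Ny\rangle|\geqslant\tfrac18.$$

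By (d) and (13), there is a Laurent polynomial $p$ with $\|p(T)\|\leqslant4M+12$ and $\|P_Np(T)|_{K_N}-C\|<\frac1{10}$. Therefore
$$|\langle p(T)x,y\rangle|\geqslant\tfrac18-\tfrac1{10}-(4M+12)\big(\|x-P_Nx\|+\|y-P_Ny\|\big).$$
Since $M$ does not depend on $N$, the right side is positive for large $N$. This proves (ii). ∎

### 4.3. Consequences

Following Morrel and Muhly [12], an operator $T$ is called *centered* if the operators $T^{*n}T^n$ and $T^mT^{*m}$, $m,n\geqslant1$, all commute.

**Corollary 11.** *There is a centered operator, arbitrarily close to a unitary one, without nontrivial closed invariant subspaces. On real or complex $L^2[0,1]$ there is a lattice automorphism without nontrivial closed invariant subspaces.*

*Proof.* We have $C_\phi=(\phi')^{-1/2}U$, where $Uf=(\phi')^{1/2}\cdot(f\circ\phi)$ is unitary and normalizes the multiplication operators. Hence all $C_\phi^{*n}C_\phi^n$ and $C_\phi^mC_\phi^{*m}$ are multiplication operators. Both $C_\phi$ and its inverse are positive, and $L^2[0,\infty)$ is lattice isometric to $L^2[0,1]$. The real case follows by complexification. ∎

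**Remark 12.** The map $\phi$ is ergodic, since invariant sets give invariant subspaces. It has no equivalent finite invariant measure. Otherwise $C_\phi$ would be unitarily equivalent to a weighted composition operator over a probability-preserving system with weight $(\phi')^{-1/2}$, and the theorem of [8] quoted in Section 1.1 would apply. Thus that theorem does not extend to nonsingular transformations, even when the weight and the Radon–Nikodym derivative are uniformly close to $1$.
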